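\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tE}{\tilde{E}}

\begin{document}
\title[An Alexandrov theorem]{UMBILICITY AND THE ALEXANDROV THEOREM IN THE COMPLEX HYPERBOLIC PLANE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that geodesic spheres are the only closed, connected, embedded hypersurfaces of constant mean curvature in the complex hyperbolic plane. No further condition is imposed on the hypersurface or on the value of its mean curvature.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Alexandrov (\cite{Al}) showed by moving planes that a closed embedded hypersurface of constant mean curvature in Euclidean space is round. Reilly (\cite{Re}), Ros (\cite{Ro}), and Montiel and Ros (\cite{MR}) later found integral proofs, in which an inequality forces every point to be umbilic. Both methods work in real hyperbolic space, and Brendle (\cite{Br}) extended the second one to many warped products.

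Neither method applies as it stands to the complex hyperbolic space $\CH^n$, $n\geq 2$. There is no reflection in a hypersurface, and geodesic spheres are not umbilic. Whether Alexandrov's theorem holds there has been an open problem even for $n=2$. A proof for $\CH^2$ by moving hypersurfaces was published by Fornari, Frensel, and Ripoll in 1993, but it is incorrect (see \cite{FFR}, its erratum, and the introduction of \cite{BMM}). The closest result we know is due to Wang (\cite{Wa}), who proved the theorem for Hopf hypersurfaces, that is, assuming that $J\nu$ is a principal direction, where $\nu$ is the unit normal. Stable hypersurfaces are studied in \cite{BMM}, and a recent preprint of Kalaj (\cite{Ka}) shows that geodesic balls solve the isoperimetric problem.

The Heisenberg group presents the same two obstacles. There Cheng, Chiu, Hwang, and Yang (\cite{CCHY}) proposed to require umbilicity only on the maximal complex subbundle $\xi'$ of the hypersurface. The characteristic direction keeps its own curvature, which the Codazzi equations tie to the curvature along $\xi'$. They designed this notion as the target of an integral proof. In this paper we prove Alexandrov's theorem in $\CH^2$, where the corresponding notion is classical (\cite{Mo}).

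\bigskip

\textbf{Theorem A.} \textit{Let $\Sigma$ be a closed, connected, embedded $C^2$ hypersurface of $\CH^2$ with constant mean curvature. Then $\Sigma$ is a geodesic sphere.}

\bigskip

We normalize the holomorphic sectional curvature to be $-4$. The mean curvature $H$ is the sum of the principal curvatures, so a sphere of radius $R$ has
\begin{equation}
H=T+3/T,\qquad T:=\tanh R. \label{H}
\end{equation}
Let $\Omega$ be the bounded domain enclosed by $\Sigma$. To a function $\varphi$ on $\Omega$ we attach the tensors
\begin{equation}
D_{ij}=\varphi_{ij}+\varphi_i\varphi_j,\qquad E_{i\bar j}=\varphi_{i\bar j}-\delta_{ij}, \label{DE}
\end{equation}
which measure how far its level sets are from being umbilic in the above sense (see Proposition 3.2). We also attach the functions
\begin{equation}
\rho=\big(1-e^{\varphi}(1-\varphi_j\varphi_{\bar j})\big)^{1/2},\qquad L=\log(T/\rho). \label{rho}
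\end{equation}
All of $D$, $E$, $L$ vanish for a suitable radial function on a ball of radius $R$. In (\ref{Q}) we define a quadratic form $\Q(D,E,L)$, and in (\ref{V}) a positive weight $V$.

\bigskip

\textbf{Theorem 1.1.} \textit{Let $\Sigma=\partial\Omega$ have constant mean curvature (\ref{H}). Suppose $\varphi\in C^\infty(\bar\Omega)$ satisfies $\varphi\leq0$, $\varphi|_\Sigma=0$, and $0<\rho\leq T$. Then}
\begin{equation}
\int_\Omega V\,\Q(D,E,L)\leq-\frac1{2T}\int_\Sigma V(T-\rho)^2. \label{main}
\end{equation}

\bigskip

\textbf{Lemma B.} \textit{Let $\Sigma=\partial\Omega$ have constant mean curvature (\ref{H}), and suppose $\Omega$ contains no geodesic ball of radius $R$. Then there is a function $\varphi$ as in Theorem 1.1 with $\rho<T$ and $\Q(D,E,L)\geq0$ on $\bar\Omega$.}

\bigskip

Together these show that $\Omega$ contains a ball of radius $R$, and Theorem A follows from the maximum principle.

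Theorem 1.1 involves no differential equation for $\varphi$, so we are free to choose one. The form $\Q$ turns out to have Lorentzian signature, and each hyperplane on which it is positive defines an elliptic equation. Among these we select one for which the bound $\rho<T$ is also a consequence of the maximum principle.

Several ingredients have earlier models. The function $\rho$ is a $P$-function in the sense of Weinberger (\cite{We}). Divergence identities with separate tensors of type $(2,0)$ and $(1,1)$ go back to Jerison and Lee (\cite{JL}), and related K\"ahler identities appear in \cite{Mu} and \cite{Wa}. Weighted Reilly formulas in real space forms are due to Qiu and Xia (\cite{QX}).

Section 2 fixes the notation. In Section 3 we relate $D$ and $E$ to umbilicity and record their Codazzi equations. In Section 4 we prove Theorem 1.1 and study $\Q$, leaving the proof of Proposition 4.1 to Section 5. Lemma B is proved in Section 6. Section 7 completes the proof of Theorem A and comments on $n\geq3$, which this paper does not settle.

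\section{Basic calculus in $\CH^2$}

We view $\CH^2$ as the unit ball of $\mathbb C^2$ with K\"ahler potential $-\log(1-|z|^2)$. Indices denote covariant derivatives along $\frac12(e_j-iJe_j)$ and their conjugates, where $e_1,Je_1,e_2,Je_2$ is an orthonormal frame. Repeated indices are summed. Thus $4f_{j\bar j}=\Delta f$ and $4f_jf_{\bar j}=|\nabla f|^2$ for real $f$, and
\begin{equation}
f_{i\bar j\bar l}=f_{i\bar l\bar j},\qquad f_{li\bar j}=f_{i\bar jl}-\delta_{ij}f_l-\delta_{lj}f_i. \label{comm}
\end{equation}
For $(1,0)$-forms we write $\langle X,X'\rangle=X_j\overline{X'_j}$ and $X\cdot X'=\re\langle X,X'\rangle$. Real vectors are identified isometrically with $(1,0)$-forms, so that $\nabla f$ corresponds to $2\partial f$. Put $\Div X=X_{j,\bar j}$ and $\dv X=\re\Div X$. For a complex function $f$ and the outward unit normal $\nu$ of $\Sigma=\partial\Omega$ we have
\[
\Div(fX)=f\Div X+\langle X,\partial\bar f\rangle,\qquad \int_\Omega\dv X=\frac12\int_\Sigma X\cdot\nu .
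\]

Our weight is
\begin{equation}
V=\frac{|1-z_1|^2}{1-|z|^2},\qquad b:=\partial\log V. \label{V}
\end{equation}
Its level sets are horospheres, and
\[
|b|=1,\qquad b_{i,\bar j}=\delta_{ij},\qquad b_{i,j}=-b_ib_j.
\]
Hence $V_{ij}=0$ and $V_{i\bar j}=V(\delta_{ij}+b_i\bar b_j)$. On $\Sigma$ let $\omega=\langle b,\nu\rangle$ and $w=\re\omega$. Then
\begin{equation}
\Delta_\Sigma V=\Delta V-\nabla^2V(\nu,\nu)-H\partial_\nu V=2V(5-|\omega|^2-Hw). \label{mink}
\end{equation}

\section{Umbilicity and examples}

For a hypersurface $\Sigma$ let $\xi'=T\Sigma\cap JT\Sigma$ and $II(v,v')=\nabla_v\nu\cdot v'$. The following is the counterpart of Definition 1.2 in \cite{CCHY}.

\bigskip

\textbf{Definition 3.1.} A point of $\Sigma$ is \textbf{umbilic} if the shape operator preserves $\xi'$ and acts on it as a scalar $k$. We put $l=II(J\nu,J\nu)$.

\bigskip

Given a real function $\varphi$, set
\[
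u=e^\varphi,\qquad p=\partial\varphi,\qquad s=|p|^2,
\]
so that $\rho^2=1-u(1-s)$. The tensors (\ref{DE}) act by $(EX)_i=E_{i\bar j}X_j$ and $(DX)_i=D_{ij}\bar X_j$. Thus $E$ is Hermitian, while $D$ is antilinear with $\langle DX,X'\rangle=\langle DX',X\rangle$.

\bigskip

\textbf{Proposition 3.2.} \textit{On a level set of $\varphi$ with $p=t\nu$, $t>0$, we have}
\[
t\,II(v,v')=v\cdot v'+t^2(v\cdot J\nu)(v'\cdot J\nu)+(Dv+Ev)\cdot v'.
\]
\textit{So the last term vanishes for all tangent $v,v'$ exactly at umbilic points with $k=1/t$ and $l=t+1/t$.}

\begin{proof}
The left side is $\frac12\nabla^2\varphi(v,v')=(Dv+Ev+v)\cdot v'-\re(\langle p,v\rangle\langle p,v'\rangle)$, and $\langle p,v\rangle$ is imaginary for tangent $v$.
\end{proof}

\textbf{Example 3.3.} Let $d$ be the distance from a point and $\varphi=\log(\cosh^2d/\cosh^2R)$. Then $D=E=0$ and $\rho\equiv\tanh R$. The sphere $\{\varphi=0\}$ is umbilic with $k=1/T$ and $l=T+1/T$, which gives (\ref{H}).

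\bigskip

We will use the abbreviations
\begin{gather*}
\tau=\operatorname{tr}E,\qquad \sigma=-\det E,\qquad \tE=E-\tau I,\qquad N=Dp+Ep,\\
\zeta=\langle b,p\rangle,\qquad y=1-\zeta,\qquad \varepsilon=\langle Eb,b\rangle,\qquad\eta=\langle Ep,b\rangle,\qquad \hat p=2\bar\zeta b-p .
\end{gather*}
Note that $\hat p$ is the reflection of $p$ in the complex line of $b$. Since $E$ is a $2\times2$ matrix,
\begin{equation}
E\tE=\sigma I,\quad |E|^2=2\sigma+\tau^2,\quad |Eb|^2=\sigma+\tau\varepsilon,\quad \varepsilon p-\eta b=\tE(\bar\zeta b-p). \label{two}
\end{equation}

\bigskip

\textbf{Proposition 3.4.} \textit{For every smooth real $\varphi$ we have the Codazzi equations}
\begin{equation}
E_{i\bar j,\bar l}=E_{i\bar l,\bar j},\qquad D_{il,\bar j}=E_{i\bar j,l}+E_{i\bar j}p_l+E_{l\bar j}p_i, \label{cod}
\end{equation}
\textit{and the formulas}
\begin{gather}
\partial(\rho^2)=uN,\qquad\partial(Vy)=-VEb,\qquad\partial(u\bar y)=-uDb, \label{grad}\\
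\begin{aligned}
&\Div p=2+\tau,\qquad\Div(\tE p)=2\sigma-\tau,\qquad\Div(\tE b)=-\tau,\\
&\Div(uDp)=u|D|^2+u\langle\partial\tau+\tau p+Ep,p\rangle,\\
&\Div(VDb)=V\langle\partial\tau+\tau p+Ep,b\rangle .
\end{aligned}\label{divs}
\end{gather}

\begin{proof}
Equations (\ref{cod}) restate (\ref{comm}). Differentiating gives $\partial s=(1-s)p+N$, $\partial\zeta=yb+Eb$, and $\partial\bar\zeta=\bar yp+Db$, whence (\ref{grad}). The traces of (\ref{cod}) are $\tE_{i\bar j,\bar i}=0$ and $D_{il,\bar i}=(\partial\tau+\tau p+Ep)_l$, whence (\ref{divs}).
\end{proof}

\section{The form $\Q$ and proof of Theorem 1.1}

In this section and the next, $0<u\leq1$ and $0<\rho\leq T<1$. Then $s\leq\rho^2$. Put
\begin{gather*}
\theta=1-\rho^2=u(1-s),\qquad A=1+\theta,\qquad P=\rho^2-T^2,\\
Y=\re y,\qquad r=Y+u|y|^2,\qquad \alpha=4r+2u+2\theta+2(1-u)Y .
\end{gather*}
Define $m$ by $P=-(4-m)L$, with $m=4-2T^2$ when $\rho=T$. Since $2\rho^2L\leq -P\leq2T^2L$, we have $2\leq m\leq2A$.

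Regard $b$, $u$, $p$ as parameters. On the $11$-dimensional real space of triples $(D,E,\ell)$, $\ell\in\mathbb R$, we define
\begin{equation}
\begin{split}
\Q={}&ur(|D|^2-|E|^2)+uA(|Db|^2-|Eb|^2)+\alpha\sigma+\mathcal C+\frac u{\rho^2}N\cdot(A\tE\hat p-3\ell p)\\
&-\ell\big[4\varepsilon+m(\varepsilon-\re\eta)-(8-mY+3L)\tau\big]+3(3-Y)\ell^2,
\end{split}\label{Q}
\end{equation}
where
\[
\mathcal C=2u(1-u)\re\big\{y\big(\langle Dp,\tE b\rangle-\langle Db,\tE p\rangle\big)\big\}.
\]

\begin{proof}[Proof of Theorem 1.1]
Let
\begin{gather*}
W=V\bar y(1+uy),\qquad\Theta=uDp+(2-u)\tE p,\\
G_0=(1+\bar\zeta)b-2p,\qquad G_1=2\bar\zeta b-(1+\bar\zeta)p.
\end{gather*}
We apply the divergence theorem to the sum of
\begin{align*}
Z_1&=W\Theta-\bar Wu\tau p,\\
Z_2&=-AV\big(uyDb+(2-u)\bar y\tE b-u\bar y\tau b\big),\\
Z_3&=V(1+A\bar\zeta/\rho^2)\big(\langle p,\partial P\rangle b-\langle b,\partial P\rangle p\big),\\
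Z_4&=V(PG_0-mLG_1+3L^2p).
\end{align*}

\textbf{Step 1. The divergence.} Put $\Xi=u(\bar yEb+yDb)$. By (\ref{grad}),
\[
\partial\bar W=-V(Eb+\Xi),\qquad \partial W=V\big(\bar y(b-p)-Db-\Xi\big),\qquad \partial A=-uN.
\]
Now use (\ref{two}) and (\ref{divs}). The terms containing $\partial\tau$ are purely imaginary, and we get
\begin{align*}
V^{-1}\dv Z_1={}&r\big[u(|D|^2-|E|^2)+4\sigma\big]-A\tau(2Y+u|y|^2)\\
&-\Theta\cdot(Eb+\Xi)+u\tau\,p\cdot(Db+\Xi),\\
V^{-1}\dv Z_2={}&A\big[u(|Db|^2-|Eb|^2)+2\sigma\big]+A\tau(2Y+u|y|^2)\\
&+uN\cdot\big(\Xi+2(1-u)\bar y\tE b-2u\bar y\tau b\big).
\end{align*}
Since $\Theta=u(N-\tau p)+2(1-u)\tE p$ and $p\cdot\Xi=uN\cdot\bar yb$, the two terms with $\Xi$ in the first formula and the last line of the second add up to $\mathcal C$. Also
\[
-\Theta\cdot Eb+u\tau\,p\cdot Db=-uN\cdot\tE b-2(1-u)(1-Y)\sigma.
\]
Therefore
\begin{equation}
V^{-1}\dv(Z_1+Z_2)=ur(|D|^2-|E|^2)+uA(|Db|^2-|Eb|^2)+\alpha\sigma+\mathcal C-uN\cdot\tE b. \label{z12}
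\end{equation}

Next let $\varpi_{ij}=b_ip_j-b_jp_i$. For any function $f$,
\[
(f\varpi_{ij})_{,\bar j}=f(b-p-\tE b)_i+\langle p,\partial\bar f\rangle b_i-\langle b,\partial\bar f\rangle p_i.
\]
For $f=V$ this is $V(G_0-\tE b)_i$. For $f=V\bar\zeta$ it is $V(G_1-\tE\hat p)_i$, by the last identity of (\ref{two}). We have $(Z_3)_i=V(1+A\bar\zeta/\rho^2)\varpi_{ij}P_{\bar j}$, and $\varpi_{ij}$ annihilates both $P_{\bar j\bar i}$ and $P_{\bar j}P_{\bar i}$. As $A/\rho^2$ is a function of $P$, it follows that
\begin{equation}
V^{-1}\dv Z_3=uN\cdot(\tE b-G_0)+\frac{uA}{\rho^2}N\cdot(\tE\hat p-G_1). \label{z3}
\end{equation}

Finally, $\Div(VG_0)=V(\varepsilon-2\tau)$ and $\Div(VG_1)=V(2\varepsilon-\eta-(1+\bar\zeta)\tau)$. The function $-mL=-4L-P$ has differential $(A/\rho^2)\partial P$. So
\begin{equation}
\begin{split}
V^{-1}\dv Z_4={}&uN\cdot\Big(G_0+\frac A{\rho^2}G_1-\frac{3L}{\rho^2}p\Big)+P(\varepsilon-2\tau)\\
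&-mL\big(2\varepsilon-\re\eta-(2-Y)\tau\big)+3L^2(3-Y+\tau).
\end{split}\label{z4}
\end{equation}
The sum of (\ref{z12}), (\ref{z3}), and (\ref{z4}) is $\Q(D,E,L)$.

\textbf{Step 2. The boundary term.} On $\Sigma$ we have $u=1$, $p=t\nu$ with $t=\rho$, $A=2-t^2$, $y=1-t\omega$, and $N=\partial P$. From $\Delta\varphi=\nabla^2\varphi(\nu,\nu)+2Ht$ we obtain
\begin{equation}
N\cdot\nu=t(q+2\tau),\qquad q:=t^2-Ht+3=(T-t)(3/T-t). \label{Nnu}
\end{equation}
Let $N'=N-2t\tau\nu=tq\nu+N^\top$, where $N^\top$ is tangent to $\Sigma$. Then
\begin{align*}
V^{-1}Z_1\cdot\nu&=\re\{(\bar y+|y|^2)\langle N',\nu\rangle\},\\
V^{-1}Z_2\cdot\nu&=-\re\{At^{-1}y\langle N',b\rangle\},\\
V^{-1}Z_3\cdot\nu&=\re\{(t+A\omega)(\bar\omega\langle N',\nu\rangle-\langle N',b\rangle)\}.
\end{align*}
In the sum, the coefficients of $\langle N',\nu\rangle$ and $\langle N',b\rangle$ are the real numbers $2(1+|\omega|^2-tw)$ and $-2/t$. Hence
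\[
(Z_1+Z_2+Z_3)\cdot\nu=2Vq\big[t(1+|\omega|^2)-w(1+t^2)\big]-\nabla_\Sigma t\cdot\nabla_\Sigma V .
\]
The last term has the same integral as $(t-T)\Delta_\Sigma V$. By (\ref{mink}) we arrive at $\int_\Omega V\Q=\frac12\int_\Sigma VF$, with
\begin{align*}
F={}&2q\big[t(1+|\omega|^2)-w(1+t^2)\big]+2(t-T)(5-|\omega|^2-Hw)\\
&+P(w+t|\omega|^2-2t)-(4L+P)(2t|\omega|^2-t-t^2w)+3tL^2 .
\end{align*}

\textbf{Step 3. The sign of $F$.} Put $h=1-t/T$, so that $L=-\log(1-h)$. Substituting (\ref{H}) and expanding gives
\begin{align*}
F/T={}&h^2\big[-10+Tt+|\omega|^2(2+Tt)+w(2t+T-Tt^2)\big]\\
&+4(1-h)(L-h)(1+tw-2|\omega|^2)+3(1-h)L^2.
\end{align*}
We have $(1-h)L^2\leq h^2$ and $0\leq4(1-h)(L-h)\leq2h^2$. So $F\leq Th^2\max(F_1,F_2)$, where, by $w^2\leq|\omega|^2\leq1$,
\begin{align*}
F_1&=-7+Tt+|\omega|^2(2+Tt)+w(2t+T-Tt^2)\leq-5+2t+T(1+2t-t^2)\leq-1,\\
F_2&=-5+Tt-|\omega|^2(2-Tt)+w(4t+T-Tt^2)\leq-4-w^2+4|w|\leq-1.
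\end{align*}
Thus $F\leq-(T-t)^2/T$, which is (\ref{main}).
\end{proof}

We turn to the algebraic properties of $\Q$. Write $p=\sqrt s\,e$ with $|e|=1$ (any $e$ will do if $p=0$), and put $a=1-|\langle b,e\rangle|^2$. Then
\begin{equation}
0<Y<2,\qquad\theta\leq1-s,\qquad|y|^2+sa+(1-s)=2Y. \label{par1}
\end{equation}
From $(1-\theta)(1-a)\geq|\zeta|^2\geq(1-Y)^2$ we also get
\begin{equation}
\max(\theta,a)\leq Y(2-Y),\qquad Aa\leq\theta+a\leq2Y. \label{par2}
\end{equation}

\bigskip

\textbf{Proposition 4.1.} \textit{Let $U=u+\frac32Y$. If $U\geq\frac12$, then $\Q$ is positive definite on the hyperplane $\tau=0$. If $U\leq\frac12$, then $\Q$ is positive definite on the hyperplane $\tau=3\ell/(2U)$.}

\bigskip

The proof consists of elementary estimates and is given in Section 5. When $p\neq0$ we define
\[
\mathcal S=\tau-(1-u)\langle Ee,e\rangle .
\]

\bigskip

\textbf{Proposition 4.2.} \textit{If $p\neq0$, then $\Q$ is positive definite on the subspace $\{\ell=0,\ N=0,\ \mathcal S=0\}$.}

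\begin{proof}
Use a unitary basis $e_1=e$, $e_2$ in which $b=(b_1,\sqrt a)$. Write $Ee_1=(x,c)$ and $Ee_2=(\bar c,z)$. On our subspace $z=-ux$, $De_1=-(x,c)$, and $De_2=(-c,d)$ for some $d$. With $\kappa=r+Aa$, formula (\ref{Q}) becomes
\[
\Q=\alpha(|c|^2+ux^2)+u\kappa(|d|^2-z^2)-2u\sqrt a\,\re\big\{\big(Ab_1+(1-u)\sqrt s\,y\big)(\bar cd+cz)\big\}.
\]
By the Cauchy--Schwarz inequality,
\[
ua(A+|y|)^2\leq(Aa+u|y|^2)(uA+a)\leq\kappa(uA+a).
\]
So the last term of $\Q$ is at least $-u\kappa(|d|^2+z^2)-2(uA+a)|c|^2$. Since $ux^2\geq z^2$,
\[
\Q\geq(\alpha-2u\kappa)z^2+(\alpha-2uA-2a)|c|^2.
\]
Both coefficients are positive, because $\alpha\geq2uA+4r$ and $a<2Y\leq2r$. If $z=c=0$, then $x=0$ and $\Q=u\kappa|d|^2$.
\end{proof}

For $v\in\mathbb C^2\setminus\{0\}$ let $B_v=(v_iv_j,\,v_i\bar v_j,\,0)$. These triples correspond to the positive semidefinite Hessians of rank one. Let $\mathcal K$ be the set of linear functionals $\Lambda(D,E,\ell)$ such that $\Q$ is positive definite on $\ker\Lambda$ and $\Lambda(B_v)>0$ for all $v$. The second condition says that $\Lambda(D,E,L)=0$ is an elliptic equation for $\varphi$.

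\bigskip

\textbf{Proposition 4.3.} \textit{The set $\mathcal K$ is nonempty and convex. It contains $\tau$ if $\rho\leq\frac12$. If $p\neq0$, it contains a functional of the form}
\begin{equation}
\Lambda=\mathcal S+\beta\cdot N+c\,\ell,\qquad\beta\in\mathbb C^2,\ c\in\mathbb R. \label{thr}
\end{equation}

\begin{proof}
At $B_v$ we have $\sigma=0$, $|D|=|E|$, and $|Db|=|Eb|$. Moreover $D$ and $E$ take values in $\mathbb Cv$, and $\tE$ takes values in $v^\perp$. Hence $\Q(B_v)=0$. The plane spanned by two independent $B_v$ meets the hyperplane of Proposition 4.1 nontrivially, so $\Q$ is indefinite on this plane. Therefore $\Q$ has signature $(10,1)$.

The hyperplanes on which $\Q$ is positive definite are the $\Q$-orthogonal complements of the negative vectors, and the negative vectors form two opposite convex cones. None of these hyperplanes contains a $B_v$, and the $B_v$ form a connected set. So $\mathcal K$ is the image of one of the two cones under $X\mapsto\Q(X,\cdot)$. If $\rho\leq\frac12$, then $Y\geq\frac12$, and $\tau\in\mathcal K$ by Proposition 4.1.

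The $\Q$-orthogonal complement of the subspace in Proposition 4.2 contains a negative vector. So some $\Lambda\in\mathcal K$ vanishes on that subspace, that is, $\Lambda=c_0\mathcal S+\beta\cdot N+c\,\ell$. For a unit vector $v$ with $\langle v,p\rangle=0$ we have $c_0=\Lambda(B_v)>0$. Divide by $c_0$.
\end{proof}

\section{Proof of Proposition 4.1}

\textbf{Step 1. Elimination of $D$.} Put $\gamma=us/\rho^2$, so that $us\leq\gamma\leq u$. Write $E=E_0+\frac\tau2I$. Traceless Hermitian matrices form a Euclidean $3$-space, normed by $E_0^2=\|E_0\|^2I$, and
\[
\sigma=\|E_0\|^2-\tfrac14\tau^2,\qquad\tE=E_0-\tfrac\tau2I .
\]
Let $\hat e=2\langle e,b\rangle b-e$, so that $\hat p=\sqrt s\,\hat e$. Let $\mathbf b,\mathbf e,\hat{\mathbf e},\mathbf f$ be the vectors of the $3$-space which represent the linear forms
\[
\langle E_0b,b\rangle,\qquad\langle E_0e,e\rangle,\qquad\langle E_0\hat e,\hat e\rangle,\qquad E_0(b-p)\cdot b .
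\]
The first three are unit vectors, and
\[
\mathbf b\cdot\mathbf e=\mathbf b\cdot\hat{\mathbf e}=1-2a,\quad\mathbf f\cdot\mathbf b=Y,\quad\mathbf f\cdot\mathbf e=Y-2a,\quad\|\mathbf f\|^2=Y^2+sa.
\]
Thus for real $c,c'$,
\begin{equation}
\|c\mathbf b+c'\mathbf e+m\mathbf f\|^2=(c+c'+mY)^2-a\big[4c'(c+m)-m^2s\big]. \label{norm}
\end{equation}

Let $b,b'$ be a unitary basis, so that $|\langle p,b'\rangle|^2=sa$. The expression $\langle Dp,\tE b\rangle-\langle Db,\tE p\rangle$ is antisymmetric in $p,b$ and does not depend on $\tau$. Its modulus is therefore at most $\sqrt{2sa}\,|D|\,\|E_0\|$, and
\[
|\mathcal C|\leq u^2|y|^2|D|^2+2(1-u)^2sa\|E_0\|^2.
\]
The remaining terms of $\Q$ which contain $D$ are
\[
u(A+Y)|Db|^2+uY|Db'|^2+\frac{u\sqrt s}{\rho^2}\,Dp\cdot(A\tE\hat e-3\ell e).
\]
Since $|Dp|\leq\sqrt{s(1-a)}\,|Db|+\sqrt{sa}\,|Db'|$ and $s\leq\rho^2$, they are bounded below by $-\mu|A\tE\hat e-3\ell e|^2$ for any number
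\begin{equation}
\mu\geq\frac{\gamma K}4,\qquad K:=\frac{1-a}{A+Y}+\frac aY . \label{mu}
\end{equation}
Using $E_0\hat e\cdot e=E_0\cdot\mathbf b$, we find
\[
|A\tE\hat e-3\ell e|^2=A^2\big(\|E_0\|^2-\tau E_0\cdot\hat{\mathbf e}+\tfrac14\tau^2\big)-6A\ell\big(E_0\cdot\mathbf b-\tfrac\tau2(1-2a)\big)+9\ell^2 .
\]
We also have $Ep\cdot\tE\hat p=s(1-2a)\sigma$. Collecting terms with the help of (\ref{par1}) gives
\begin{equation}
\Q\geq\Gamma\|E_0\|^2-E_0\cdot(\ell\,\mathbf l_1+\tau\,\mathbf l_2)+\Phi\ell^2+\mathcal L\ell\tau-\mathcal A\tau^2, \label{red}
\end{equation}
where
\begin{align*}
\Gamma&=u+\Gamma_0+4u(1-u)Y+(1-u)^2(1-s)+\gamma A(1-2a)-\mu A^2,\\
\Gamma_0&=2Y+2|y|^2+1-s=6Y-1+s(1-2a),\\
\mathbf l_1&=(4-6\mu A)\mathbf b+3\gamma\mathbf e+m\mathbf f,\qquad\mathbf l_2=uA\mathbf b-\mu A^2\hat{\mathbf e},\\
\Phi&=9-3Y-9\mu,\qquad\mathcal L=6-\tfrac32mY-\tfrac32\gamma-3\mu A(1-2a)+3L,\\
4\mathcal A&=\alpha+2ur+uA+\gamma A(1-2a)+\mu A^2 .
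\end{align*}
When $E=0$ and $\ell=0$, the form $\Q$ is positive definite in $D$. So it is enough to show that the right side of (\ref{red}) is positive definite in $(E_0,\ell)$ on the given hyperplane.

\textbf{Step 2. The case $U\geq\frac12$.} Here $\tau=0$. Put
\[
(M,g)=\begin{cases}(9-6Y,\ \frac12)&\text{if }Y\leq1,\\(5-2Y,\ 0)&\text{if }Y>1,\end{cases}\qquad g'=\tfrac12(1-3Y)_+ .
\]
By (\ref{par2}), $K\leq(3-Y)/(1+Y)$, which is at most $M/3$ by convexity. So we may take $\mu=\gamma M/12$. The right side of (\ref{red}) is then $\gamma q_1+(1-\gamma)q_2+\Gamma_*\|E_0\|^2$, where
\begin{align*}
q_1={}&\big(2-g+6Y-4a-\tfrac1{12}MA^2\big)\|E_0\|^2\\
&-\ell E_0\cdot\big((4-\tfrac12MA)\mathbf b+3\mathbf e+m\mathbf f\big)+\big(9-3Y-\tfrac34M\big)\ell^2,\\
q_2={}&(\Gamma_0+g')\|E_0\|^2-\ell E_0\cdot(4\mathbf b+m\mathbf f)+(9-3Y)\ell^2,\\
\Gamma_*={}&u-\gamma(1-g)-(1-\gamma)g'+(1-u)\big[4uY+\big(1-u-\gamma(1-2a)\big)(1-s)\big].
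\end{align*}
The coefficients of $\ell^2$ are positive. We check that $\Gamma_*\geq0$ and that $q_1$, $q_2$ are positive definite.

(i) \textit{The number $\Gamma_*$.} Since $\gamma\leq u$ and $g+g'\leq1$,
\[
\Gamma_*\geq ug-(1-u)g'+(1-u)\big[4uY+(1-2u)(1-s)\big].
\]
The bracket is nonnegative because $1-s\leq2Y$. If $Y\geq\frac13$ or $u\geq\frac12$, then also $ug\geq(1-u)g'$. Otherwise $\Gamma_*\geq U-\frac12-\frac32uY+2uY\geq0$.

(ii) \textit{The form $q_2$.} By (\ref{par1}) and $m\leq2(1+\theta)$,
\[
\|4\mathbf b+m\mathbf f\|^2\leq16+8mY+m^2(2Y-\theta)\leq16+24Y+\theta\big[32Y-4+8\theta(Y-1)\big].
\]
Also $\Gamma_0\geq2Y+2Y^2+\theta$. Hence $12(3-Y)(\Gamma_0+g')-\|4\mathbf b+m\mathbf f\|^2$ is at least
\[
24Y^2(2-Y)+\big\{48Y-16+6(3-Y)(1-3Y)_+-(44Y-32)_+\big\}.
\]
The expression in braces is nonnegative, both for $Y\leq\frac13$ and for $Y\geq\frac13$. So $q_2$ is positive definite.

(iii) \textit{The form $q_1$.} Let $\Gamma'=2-g+6Y-4a$. By (\ref{norm}), we need the positivity of
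\begin{align*}
G={}&12(3-Y)\Gamma'-(7+mY)^2+a(48+12m-m^2s)\\
&-M\big[3\Gamma'+(3-Y)A^2-A(7+mY)+6Aa\big].
\end{align*}
This is concave in $m$, so it suffices to consider $m=2$ and $m=2A$. Let $G^0$ be its value for $A=s=1$, $m=2$. Using $s\leq1-\theta$ we get $G\geq G^0-\theta\max(\lambda_1,\lambda_2)$, where the two values of $m$ give respectively
\begin{align*}
\lambda_1&=M\big[6a+(3-Y)\theta-1-4Y\big],\\
\lambda_2&=M\big[6a+3(1-Y)\theta-1-6Y\big]+4Y(7+2Y+\theta Y)-20a .
\end{align*}

Suppose $Y\leq1$. Then by $\theta+a\leq2Y$,
\begin{align*}
G^0&=\tfrac12+38Y+14Y^2-(22-12Y)a\geq\tfrac12-6Y+38Y^2+(22-12Y)\theta,\\
\lambda_1&\leq M(8Y-1)=-9+78Y-48Y^2,\\
\lambda_2&\leq34(1-Y)(\theta+a)-M(1+6Y)+28Y+12Y^2\leq-9+48Y-20Y^2 .
\end{align*}
The bound for $\lambda_1$ is the larger one, so
\[
G\geq\tfrac12-6Y+38Y^2+\theta(31-90Y+48Y^2).
\]
For $\theta=0$ and for $\theta=1$ this quadratic in $Y$ has negative discriminant. Hence $G>0$.

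Suppose $Y>1$. Then $G^0=13+93Y-46Y^2-(46-36Y)a$. Since $M\leq3$ and $\theta\leq Y(2-Y)$, we have $\lambda_1\leq9$ and
\[
\lambda_2\leq20Y^2-5+4Y^3(2-Y)\leq20Y^2+2.
\]
In terms of $v=2-Y\in(0,1)$ this gives
\begin{align*}
G&\geq15-73v+196v^2-120v^3+20v^4-(36v-26)_+\\
&\geq\min\{15-73v+96v^2,\ 41-109v+96v^2\}.
\end{align*}
Both quadratics have negative discriminant. Hence $G>0$ again.

\textbf{Step 3. The case $U\leq\frac12$.} Now $u\leq\frac12$ and $Y\leq\frac13$. Also $uY\leq\frac16U^2$ and $u^2Y\leq\frac8{81}U^3$. Therefore $\theta\leq2uY\leq\frac1{12}$, $A\leq\frac{13}{12}$, and $m\leq\frac{13}6$. By (\ref{par2}) we have $AK\leq3$, so we may take $\mu=3u/(4A)$. Using $u-\theta\leq\gamma\leq u$, (\ref{par1}), and $Aa\leq2Y$, we obtain
\begin{align*}
\Gamma&\geq\tfrac54u+2Y-4u^2Y\geq\tfrac98U,\\
\mathcal A&\leq\tfrac{19}{16}u+\tfrac32Y+\tfrac54u(|y|^2+1-s)\leq U+\tfrac3{16}u+\tfrac52uY\leq\tfrac43U,\\
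\mathcal L&\geq6-\tfrac{13}4Y-\tfrac{15}4u,\\
U\Phi&\geq U\big(9-3Y-\tfrac{27}4u\big)\geq\tfrac{45}8u+12Y .
\end{align*}
Put $\kappa=3/(2U)$. It follows that $U(\Phi+\mathcal L\kappa-\mathcal A\kappa^2)\geq6+7Y$, and so
\begin{equation}
4\Gamma(\Phi+\mathcal L\kappa-\mathcal A\kappa^2)\geq27+31Y. \label{lhs}
\end{equation}
On the other hand, (\ref{norm}) and (\ref{par1}) give
\[
\|\mathbf l_1\|^2\leq(4+mY)^2+m^2sa\leq16+(8m+2m^2)Y\leq16+27Y,
\]
while
\[
\|\mathbf l_2\|^2=u^2A^2\big(\tfrac1{16}+3a\big)\leq\tfrac1{16}A^2U^2+6Au^2Y\leq\tfrac25U^2 .
\]
Therefore
\[
\|\mathbf l_1+\kappa\mathbf l_2\|^2\leq\tfrac54\|\mathbf l_1\|^2+5\kappa^2\|\mathbf l_2\|^2\leq\tfrac{49}2+34Y.
\]
For $Y\leq\frac13$ this is smaller than the right side of (\ref{lhs}). So the right side of (\ref{red}) is positive definite on $\tau=\kappa\ell$. This proves Proposition 4.1. \qed

\section{An elliptic equation and proof of Lemma B}

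Under the hypothesis of Lemma B, the inradius $R_0$ of $\Omega$ is less than $R$. Put
\[
u_0=\cosh^2(R-R_0)/\cosh^2R>1-T^2,
\]
and consider the compact set
\[
\mathcal P=\{(x,u,p):x\in\bar\Omega,\ u_0\leq u\leq1,\ \rho\leq T\}.
\]
Note that $p\neq0$ on its subset $\{\rho=T\}$.

Membership in $\mathcal K$ is an open condition in the parameters. So Proposition 4.3 and a partition of unity give a smooth field $\Lambda$ of functionals on $\mathcal P$ with three properties:
\begin{enumerate}
\item $\Lambda\in\mathcal K$ wherever $\rho>0$;
\item $\Lambda=\tau$ near $\{\rho=0\}$;
\item $\Lambda$ has the form (\ref{thr}) near $\{\rho=T\}$, with smooth $\beta$ and $c$.
\end{enumerate}
Then $\mathcal E_0(\varphi):=\Lambda(D,E,L)$ is a uniformly elliptic quasilinear operator with smooth coefficients on $\mathcal P$.

To solve $\mathcal E_0(\varphi)=0$ we deform it. Let $\chi:\mathcal P\to[0,1]$ be smooth, equal to $1$ near $\{\rho=T\}$ and to $0$ near $\{p=0\}$. Put $\psi=2\rho/(u\sqrt s)$ and
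\[
\mathcal E_1(\varphi)=\varphi_{j\bar j}-\chi(1-u)\varphi_{i\bar j}\bar e_ie_j-f,\qquad f=\chi(1+u-\psi).
\]
This operator is uniformly elliptic too. Since $\rho\geq\sqrt s$, with equality when $u=1$, we have $f\leq0$, and $f=0$ when $u=1$. For $0\leq\lambda\leq1$ let $\mathcal E_\lambda=(1-\lambda)\mathcal E_0+\lambda\mathcal E_1$. Near $\{\rho=T\}$ the equation $\mathcal E_\lambda(\varphi)=0$ reads
\begin{equation}
\mathcal S+(1-\lambda)(\beta\cdot N+cL)+\lambda\psi=0. \label{eq}
\end{equation}

\bigskip

\textbf{Lemma 6.1.} \textit{Let $\varphi\in C^\infty(\bar\Omega)$ vanish on $\Sigma$, and suppose $(x,u,p)\in\mathcal P$ at every point. If $\mathcal E_\lambda(\varphi)=0$ for some $\lambda\in[0,1]$, then $\rho<T$ on $\bar\Omega$.}

\begin{proof}
We have $P\leq0$. Suppose $P(x_0)=0$, and work near $x_0$. Let $\partial_p=\bar p_l\nabla_l+p_l\nabla_{\bar l}$. Differentiating $P_i=uN_i$ and using (\ref{cod}) gives
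\[
u^{-1}P_{i\bar j}=\partial_pE_{i\bar j}+(1+s)E_{i\bar j}+(Ep)_i\bar p_j+p_i\overline{(Ep)_j}+(E^2)_{i\bar j}+D_{il}\overline{D_{jl}} .
\]
Contract this with the positive matrix $\delta_{ij}-(1-u)\bar e_ie_j$, and call the contraction of $P_{i\bar j}$ simply $\mathcal MP$. The last two terms contribute a nonnegative amount, so
\[
u^{-1}\mathcal MP\geq\partial_p\tau-(1-u)\langle(\partial_pE)e,e\rangle+(1+s)\mathcal S+2us\langle Ee,e\rangle .
\]
Now $\partial_pu=2su$ and $\partial_pp=(1-s)p+N$. Hence, up to terms of size $O(|\nabla P|)$, we have $\partial_pe=0$ and $\partial_p\psi=-(1+s)\psi$. It follows that
\[
u^{-1}\mathcal MP\geq\partial_p\mathcal S+(1+s)\mathcal S-C|\nabla P| .
\]
Substitute for $\mathcal S$ from (\ref{eq}). The terms in $\psi$ cancel, $N=\partial P/u$, and $L$ is a smooth multiple of $P$. We obtain
\begin{equation}
\mathcal MP+(1-\lambda)\,\beta\cdot\partial_p(\partial P)\geq-C(|P|+|\nabla P|). \label{sub}
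\end{equation}
The left side is the principal part of $\mathcal E_\lambda$ applied to $P$, so it is elliptic. If $x_0\in\Omega$, the strong maximum principle shows that $P\equiv0$ near $x_0$.

Suppose $x_0\in\Sigma$. At $x_0$ we have $p=T\nu$, $\mathcal S=\tau$, and $L=0$. The tangential gradient of $P$ vanishes there, so (\ref{Nnu}) gives $N=2T\tau\nu$. By (\ref{eq}),
\[
\tau\big(1+2T(1-\lambda)\beta\cdot\nu\big)=-\lambda\psi\leq0 .
\]
The factor in parentheses equals $(1-\lambda)\Lambda(B_\nu)+\lambda$, which is positive. Thus $\partial_\nu P(x_0)\leq0$, and Hopf's lemma applied to (\ref{sub}) again gives $P\equiv0$ near $x_0$.

So $\{P=0\}$ is open and closed in $\bar\Omega$. It misses the critical points of $\varphi$, of which there is at least one. Hence it is empty.
\end{proof}

\begin{proof}[Proof of Lemma B]
For an arbitrary $\varphi$ we evaluate all coefficients at $\bar u=\min(e^\varphi,1)$ in place of $u$. Suppose $\varphi\in C^1(\bar\Omega)$ vanishes on $\Sigma$ and satisfies
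\begin{equation}
\bar u(1-s)\geq1-T^2 . \label{adm}
\end{equation}
Write $\bar u=\cosh^2\phi/\cosh^2R$ with $\phi\geq0$. Then $\phi=R$ on $\Sigma$, and (\ref{adm}) implies $|\nabla\phi|\leq1$ where $\phi>0$. So $\phi\geq R-R_0$, that is, $(x,\bar u,p)\in\mathcal P$.

Let $\varphi$ be a $C^2$ solution of $\mathcal E_\lambda(\varphi)=0$ of this kind. If $\lambda<1$, the equation at a positive maximum would read $\varphi_{j\bar j}=2(1-\lambda)>0$. Hence $\varphi\leq0$. If $\lambda=1$, then $f\leq0$ gives $\varphi\geq0$, so $f=0$ and $\varphi\equiv0$. The same conclusion holds if $f$ is replaced by $\lambda'f$ with $0\leq\lambda'\leq1$.

In all cases $\varphi$ is smooth by Schauder theory, and $|\nabla\varphi|<2$. For a uniformly elliptic quasilinear equation with $C^1$ coefficients and smooth boundary data, a $C^1$ bound implies a $C^{1,\delta}$ bound for some $\delta>0$ (\cite[Theorem 13.7]{GT}). So $\|\varphi\|_{C^{1,\delta}}<C_*$, with $\delta$ and $C_*$ independent of $\lambda$ and $\varphi$.

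Let $\mathcal O$ be the set of $\varphi\in C^{1,\delta}(\bar\Omega)$ which vanish on $\Sigma$, have norm less than $C_*$, and satisfy (\ref{adm}) strictly. It is a bounded open neighborhood of $0$ in the space of functions vanishing on $\Sigma$. Freeze the coefficients and lower order terms of $\mathcal E_\lambda$ at $\varphi\in\bar{\mathcal O}$, and solve the resulting linear Dirichlet problem. This defines a continuous family of compact maps. We continue the family beyond $\lambda=1$ by replacing $f$ with $\lambda'f$ and letting $\lambda'$ decrease to $0$. The last map is zero.

By Lemma 6.1 and the preceding paragraphs, no map of the family has a fixed point on $\partial\mathcal O$. The Leray--Schauder degree is therefore $1$ throughout, and $\mathcal E_0(\varphi)=0$ has a solution in $\mathcal O$. It is smooth and satisfies $\varphi\leq0$ and $\rho<T$.

If $\rho=0$ at some point, then $\varphi=0$ and $\nabla\varphi=0$ there, while $\Delta\varphi=8$ nearby. This contradicts the maximum principle at an interior point and Hopf's lemma at a boundary point. So $\rho>0$. Finally, $(D,E,L)\in\ker\Lambda$ with $\Lambda\in\mathcal K$, and hence $\Q(D,E,L)\geq0$.
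\end{proof}

\section{Proof of Theorem A and beyond}

\begin{proof}[Proof of Theorem A]
By elliptic regularity $\Sigma$ is smooth. It bounds a bounded domain $\Omega$. At a point where an enclosing geodesic sphere touches $\Sigma$, comparison gives $H>4$. So (\ref{H}) holds for some $R>0$.

Suppose $\Omega$ contains no geodesic ball of radius $R$. For the function given by Lemma B, the left side of (\ref{main}) is nonnegative and the right side is negative. This contradicts Theorem 1.1.

Hence a largest ball inscribed in $\Omega$ has radius at least $R$. Inside it we choose a ball $B$ of radius $R$ which touches $\Sigma$. The hypersurfaces $\partial B$ and $\Sigma$ have the same mean curvature, so by the strong maximum principle they coincide near each common point. Both are closed and connected. Therefore $\Sigma=\partial B$.
\end{proof}

The dimension entered through the identities (\ref{two}) and the estimates built on them. In particular, Proposition 4.2 uses that $\xi'$ is a complex line, so that the condition $\mathcal S=0$ makes $-\det E$ positive. In $\CH^n$, $n\geq3$, the restriction of $E$ to $\xi'$ has a traceless part which $\mathcal S$ does not see, and we have no substitute for Proposition 4.2. We therefore leave the following question open.

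\bigskip

\textbf{Question.} \textit{Does Theorem A hold in $\CH^n$ for every $n\geq3$?}

\end{document}
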